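\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\V}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[The inactive phase of parity conserving models]{The inactive phase of one-dimensional parity conserving models, via a domain preserving splitting scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the stochastic heat equation on the line with Wright--Fisher noise and a symmetric selection of strength $s$ that favours the locally rare type. We prove that the two types cannot coexist when $s$ is small, and that the solution clusters at the sharp rate $t^{-1/2}$. The estimates are obtained for a domain preserving Lie--Trotter scheme, uniformly in the mesh. They also show that parity conserving branching annihilating random walks on $\Z$ die out at small branching rates, and that the one-dimensional Neuhauser--Pacala model of any range clusters for $\alpha$ close to $1$. This establishes the inactive phase predicted by Cardy and T\"auber.
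\end{abstract}

\maketitle

{\small\noindent{\bf AMS Classification.} 60H15, 60H35, 60K35, 82C22.

\medskip\noindent{\bf Keywords.} Stochastic partial differential equations. Domain preserving splitting schemes. Branching annihilating random walks. Coexistence. Interface tightness.}

\section{Introduction}

Many spatial models have two absorbing states that are exchanged by a symmetry. One example is the competition model of Neuhauser and Pacala~\cite{NP}. Another is the stepping stone model with heterozygote advantage of Blath, Etheridge and Meredith~\cite{BEM}. In both, a parameter $s\ge0$ measures the advantage of the locally rare type. For $s=0$ the one-dimensional system clusters, while for strong selection the types can coexist. The basic question is whether an arbitrarily small $s>0$ already produces coexistence.

By duality, this asks whether random walks with the parity conserving reactions $A\to3A$ and $2A\to\emptyset$ survive at arbitrarily small branching rates. Using a nonrigorous renormalisation argument, Cardy and T\"auber~\cite{CT} predicted that in dimension one they do not. There should be an \emph{inactive phase} $0\le s<s_c$, with $s_c>0$, in which the density decays like $t^{-1/2}$. The corresponding conjectures for population models appear in~\cite{BEM,SS1} and are supported by simulations~\cite{SV}.

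Our purpose is to prove that this phase exists. We first treat the continuum equation for this class of models~\cite{ACDM},
\begin{equation}\label{spde}
\partial_tu=\tfrac12\partial_x^2u+b(u)+\sqrt{1-u^2}\,\dot W,\qquad u(0,\cdot)=u_0,
\end{equation}
where $x\in\R$, $u\in[-1,1]$, $\dot W$ is space-time white noise, and the main example of drift is $b(u)=-su(1-u^2)$.

The passage from a splitting scheme to the SPDE follows Br\'ehier, Cohen and Custers~\cite{BCC}. For SPDEs driven by one Brownian motion, with coefficients vanishing at $\pm1$, they alternate the heat flow with a pointwise random map of $[-1,1]$. They then deduce a qualitative property of the SPDE, the invariance of $[-1,1]$, from that of the scheme. We likewise split~\eqref{spde} into
\begin{equation}\label{split}
\partial_tv_1=b(v_1)+\sqrt{1-v_1^2}\,\dot W\qquad\text{and}\qquad\partial_tv_2=\tfrac12\partial_x^2v_2.
\end{equation}
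We choose the pointwise map so that it preserves more than the domain: the scheme is a local average of spins $\pm1$, each of which is a product of earlier spins.

For small $s$ we prove that
\[
\E[1-u(t,x)u(t,y)]\le C(1+|x-y|)\,t^{-1/2},
\]
first for the scheme (Theorem~\ref{thm-main}) and then for the SPDE (Corollary~\ref{cor-spde}). The estimates allow other choices of the mesh parameters. These give the inactive phase for the nearest neighbour stepping stone model, for branching annihilating random walks, and for the Neuhauser--Pacala and rebellious voter models.

The main step is the following recursion. The ancestry of a spin is linear modulo $2$. When an ancestor branches into three, the resulting cluster is therefore the sum of three dependent copies of the original cluster. Once two of these copies agree, they cancel. If the excursions of a cluster away from a single particle are rare and small, the three copies move almost like random walks. Two out of three such walks meet in a time that has a moment of order greater than one. This bounds the size of an excursion in terms of the size of excursions. In discrete time the argument is an induction on the number of steps.

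Let us describe earlier work. Coexistence for strong selection is proved in~\cite{NP,BEM,SS1}. In dimensions $d\ge2$, the Neuhauser--Pacala model has coexistence for weak selection as well~\cite{CP,CMP}. In dimension one, extinction or interface tightness is known for voter models~\cite{CD} and for systems with a special structure, such as nearest neighbour double branching or swapping~\cite{Su,SS2,BN}. Swart~\cite{Sw} derived noncoexistence from a strong form of interface tightness, which is a hypothesis in his result. The extinction theorem of Bramson and Gray~\cite{BG} concerns $A\to2A$, for which a single particle can die out. Fronts of~\eqref{spde} under weak selection are studied in~\cite{MMR}. To our knowledge, noncoexistence was not known for any $s>0$ for~\eqref{spde}, for the model of~\cite{BEM}, for the rebellious voter model, or for the Neuhauser--Pacala model of range at least two.

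Several tools below are classical. Duality modulo $2$ is from~\cite{Gr,NP,BEM}. Splitting schemes for square-root noise are used in~\cite{DCM}. The Vandermonde determinant is the usual harmonic function for noncolliding walks~\cite{KOR}, and we bound passage times as in~\cite{AIM}. What is new is the recursion above. We do not prove that the transition point is unique, and we do not treat large $s$ for~\eqref{spde}. Reflection symmetry is assumed throughout.

Section~\ref{sec-set} fixes the setting. Section~\ref{sec-scheme} defines the scheme and states the results for~\eqref{spde}, which are proved in Section~\ref{sec-proofs}. Section~\ref{sec-gen} deals with the lattice models.

\section{Setting}\label{sec-set}

\subsection{The SPDE}

We fix an odd integer $k\ge3$.

\begin{assumption}\label{ass-ic}
The initial value $u_0\colon\R\to[-1,1]$ is deterministic and continuous.
\end{assumption}

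\begin{assumption}\label{ass-b}
For some $s\in[0,1]$ and some probability vector $(\pi_3,\pi_5,\dots,\pi_k)$,
\[
b(u)=s\sum_j\pi_j(u^j-u).
\]
\end{assumption}

\begin{defi}\label{def-sol}
A solution of~\eqref{spde} is a continuous adapted field with values in $[-1,1]$ such that, for every $\psi\in C_c^\infty(\R)$,
\[
\langle u(t),\psi\rangle-\langle u_0,\psi\rangle-\int_0^t\bigl(\tfrac12\langle u(r),\psi''\rangle+\langle b(u(r)),\psi\rangle\bigr)\dd r
\]
is a martingale starting at $0$ with quadratic variation $\int_0^t\langle1-u(r)^2,\psi^2\rangle\dd r$.
\end{defi}

Koskela and Tough~\cite{KT} prove weak existence and uniqueness in law of $[0,1]$-valued solutions of
$\partial_tp=\frac12\partial_x^2p+f(p)+\sqrt{p(1-p)}\,\dot W$
for every Borel function $f$ with $-Cp\le f(p)\le C(1-p)$. This applies to $p=(1-u)/2$, because $b$ is a polynomial that vanishes at $\pm1$. Hence the solution of~\eqref{spde} is unique in law.

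\subsection{Two moment inequalities}

Let $(d_l)$ be martingale differences, and let $(Z_l)$ be nonnegative and adapted, for a filtration $(\mathcal G_l)$. Then
\begin{align}
\E\max_L\Bigl|\sum_{l\le L}d_l\Bigr|^{5/2}&\le C\,\E\Bigl(\sum_l\E[d_l^2\mid\mathcal G_{l-1}]\Bigr)^{5/4}+C\sum_l\E|d_l|^{5/2},\label{ros1}\\
\E\Bigl(\sum_lZ_l\Bigr)^{5/4}&\le C\,\E\Bigl(\sum_l\E[Z_l\mid\mathcal G_{l-1}]\Bigr)^{5/4}+C\sum_l\E Z_l^{5/4}.\label{ros2}
\end{align}
The first is the Burkholder--Rosenthal inequality~\cite[Theorem 21.1]{Bu}. To get the second, take $d_l=\pm\sqrt{Z_l}$ with independent fair signs, and apply Jensen's inequality to the signs.

\section{A domain preserving Lie--Trotter splitting scheme}\label{sec-scheme}

\subsection{Construction of the scheme}

For an integer $n\ge2$, set $h=2/n$, $\tau=h^2/2$ and $t_m=m\tau$. Note that $1/n=\tau/h$. The map
\[
\varphi(v)=v+\tau b(v)=(1-s\tau)v+s\tau\sum_j\pi_jv^j
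\]
sends $[-1,1]$ into itself and fixes $-1$, $0$ and $1$. Given $u_m\colon h\Z\to[-1,1]$, we treat the two equations in~\eqref{split} in turn.
\begin{itemize}
\item Draw conditionally independent spins $\eta_m(x,i)\in\{-1,1\}$, for $x\in h\Z$ and $1\le i\le n$, with mean $\varphi(u_m(x))$. Average them over $i$.
\item Apply one explicit finite difference step for the heat equation. Its kernel is $Q(0)=\frac12$, $Q(\pm h)=\frac14$.
\end{itemize}
Starting from the restriction of $u_0$ to $h\Z$, this gives the scheme
\begin{equation}\label{scheme}
u_{m+1}(x)=\sum_yQ(y)\,\frac1n\sum_{i=1}^n\eta_m(x+y,i).
\end{equation}

\subsection{Main results}

Assumptions~\ref{ass-ic} and~\ref{ass-b} hold in the three statements below.

\begin{proposition}\label{prop-conv}
The scheme~\eqref{scheme} takes values in $[-1,1]$. As $n\to\infty$, its bilinear interpolation converges in law, for the locally uniform topology, to the solution of~\eqref{spde}.
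\end{proposition}

\begin{theorem}\label{thm-main}
There are $s_0,c,C\in(0,\infty)$, depending only on $k$, such that the following holds for all $s\le s_0$, $n\ge2$, $t_m\ge1$ and $x,y\in h\Z$.
\begin{enumerate}
\item[(i)] For every $u_0$, $\ \E[1-u_m(x)u_m(y)]\le C(1+|x-y|)\,t_m^{-1/2}$.
\item[(ii)] If $u_0=0$, then $\E[1-u_m(x)u_m(y)]\ge c\min\bigl(1,|x-y|\,t_m^{-1/2}\bigr)$.
\item[(iii)] If $u_0(z)=\operatorname{sign}(z)$ for $|z|>L$, then $\E\bigl[h\sum_z(1-u_m(z)^2)\bigr]\le C(1+L)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor-spde}
Let $s\le s_0$. For all $t\ge1$ and $x,y\in\R$, the solution of~\eqref{spde} satisfies
\[
\E[1-u(t,x)u(t,y)]\le C(1+|x-y|)\,t^{-1/2}.
\]
In particular, every invariant law is a mixture of the constant states $-1$ and $1$. If $u_0=0$, the left-hand side is at least $c\min(1,|x-y|\,t^{-1/2})$. If $u_0$ is as in (iii), then
\[
\sup_{t\ge1}\E\int_\R(1-u(t,x)^2)\dd x\le C(1+L).
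\]
\end{corollary}

\section{Proof of the main results}\label{sec-proofs}

\subsection{Auxiliary processes}\label{sec-aux}

With Section~\ref{sec-gen} in mind, we now allow arbitrary $h,\tau\in(0,1]$, $n\ge1$ and $s\in[0,1]$. Let $Q$ be a probability on $h\Z$. Let $\nu$ be a probability on lists $(y_1,\dots,y_j)$ of points of $h\Z$, with $j\in\{3,5,\dots,k\}$. We write $z^-=\max(-z,0)$.

\begin{assumption}\label{ass-Q}
There is $\Lambda\ge1$ with the following properties.
\begin{enumerate}
\item[(i)] $Q$ and $\nu$ are invariant under $y\mapsto-y$, and all their displacements are bounded by $\Lambda$.
\item[(ii)] $\tau/\Lambda\le\sum_yy^2Q(y)\le\Lambda\tau$.
\item[(iii)] If $\xi,\xi'$ are independent with law $Q$, then for all $g\in h\Z$ with $g\ge0$,
\[
\E(g+\xi-\xi')^-\le\frac\Lambda n\,\PP(g+\xi-\xi'=0).
\]
\end{enumerate}
\end{assumption}

From now on, constants depend only on $\Lambda$ and $k$. For the scheme~\eqref{scheme}, $\nu$ is obtained by drawing $j$ with law $\pi$ and then $j$ independent displacements with law $Q$. Assumption~\ref{ass-Q} then holds with $\Lambda=2$. Indeed, the two sides of (iii) are both $3h/8$ for $g=0$. They are $h/16$ and $h/4$ for $g=h$. The left-hand side vanishes for $g\ge2h$.

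An \emph{individual} is a pair $a=(x,i)\in h\Z\times\{1,\dots,n\}$, with \emph{site} $x=x(a)$ and \emph{label} $i$. Distances and diameters always refer to sites. For every $m\ge1$ and every $a$, draw independently a list $\Pi_m(a)$ of individuals as follows.
\begin{itemize}
\item With probability $1-s\tau$, the list has one entry, at the site $x(a)+\xi$, where $\xi$ has law $Q$.
\item Otherwise $a$ \emph{branches}. The list then has entries at the sites $x(a)+y_1,\dots,x(a)+y_j$, where $(y_1,\dots,y_j)$ has law $\nu$.
\end{itemize}
All labels are independent and uniform. We add finite sets modulo $2$, that is, by symmetric difference. The \emph{cluster} of $a$ is the process
\[
Y_0^a=\{a\},\qquad Y_m^a=\sum_{a'\in Y_{m-1}^a}\ \sum_{a''\in\Pi_m(a')}\{a''\}.
\]
All clusters use the same lists, and $\F_m$ is generated by $\Pi_1,\dots,\Pi_m$. A cluster has odd cardinality, so it is never empty. Equal clusters stay equal. The recursion is linear, so after any step a cluster is the sum of the clusters started from its elements.

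\begin{lemma}\label{lem-dual}
Consider the scheme~\eqref{scheme}. Let $a,a'$ be individuals at the sites $x+\xi$ and $y+\xi'$. Here $\xi,\xi'$ have law $Q$, the labels are uniform, and all these choices are independent. Then
\[
\E[u_{m+1}(x)u_{m+1}(y)]=\E\prod_{e\in Y_m^a+Y_m^{a'}}\varphi\bigl(u_0(x(e))\bigr).
\]
\end{lemma}

\begin{proof}
Draw $\eta_0$ as in the scheme, and define $\eta_m(e)=\prod_{e'\in\Pi_m(e)}\eta_{m-1}(e')$ for $m\ge1$. Given the past, the factors are independent and have mean $u_m(x(e))$, by~\eqref{scheme}. So the spins $\eta_m(e)$ are conditionally independent with mean $\varphi(u_m(x(e)))$, and this construction realises the scheme.

The left-hand side equals $\E[\eta_m(a)\eta_m(a')]$. Expand this product down to time $0$ and cancel the squares. The lists are then used in reverse order, which does not change their law.
\end{proof}

Fix a \emph{horizon} $M\ge0$. A time $m\le M$ is a \emph{renewal time} of a cluster if the cluster is a singleton at time $m$, or if $m=M$. The \emph{position} of a singleton is its site. The position at time $M$ is the leftmost or the rightmost site of the cluster, according to an independent fair coin. Each cluster has its own coin, and the coins are added to $\F_M$.

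A \emph{cycle} is the part of the path between two consecutive renewal times $\sigma<\sigma'$. Its \emph{displacement} $\Delta$ is the change of position. Its \emph{radius} $r\ge|\Delta|$ is the largest distance from its starting site that the cluster reaches during the cycle. Its \emph{size} is
\[
S=1+\tau(\sigma'-\sigma)+r^2.
\]
A cycle is an \emph{excursion} if its first step is a branching. Any other cycle lasts one step and has a displacement with law $Q$.

Set $K_0=1$. For $M\ge1$, let $K_M$ be the maximum over the horizons $1,\dots,M$ of $\E S^{5/4}$, for a first cycle that starts with a branching. The sequence $(K_M)$ is finite and nondecreasing. The next two propositions are the core of the paper.

\begin{proposition}\label{prop-exc}
Under Assumption~\ref{ass-Q}, there are $s_1>0$ and $C_0<\infty$ such that $K_M\le C_0$ for all $M$ whenever $s\le s_1$.
\end{proposition}

\begin{proposition}\label{prop-pair}
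Under Assumption~\ref{ass-Q}, there is $s_0\in(0,s_1]$ such that the following holds for $s\le s_0$. Let $a,a'$ be individuals at distance $g$, and let $t=M\tau$. Then
\begin{align}
\PP(Y_M^a\ne Y_M^{a'})&\le C(1+g)(1+t)^{-1/2},\label{pair1}\\
\E\bigl[\diam(Y_M^a\cup Y_M^{a'});\,Y_M^a\ne Y_M^{a'}\bigr]&\le C(1+g),\label{pair2}\\
\E\max_{e\in Y_M^a}|x(e)-x(a)|^{5/2}&\le C(1+t)^{5/4}.\label{pair3}
\end{align}
\end{proposition}

We prepare the proofs with two lemmas. In both, the horizon is $M$, and $\delta\le1$ is a number such that
\begin{equation}\label{hyp}
sK_M\le\delta.
\end{equation}
Their constants depend neither on $M$ nor on $K_M$.

\begin{lemma}\label{lem-one}
Let $0=\sigma_0<\sigma_1<\cdots$ be the renewal times of a cluster, and let $\Delta_l,r_l,S_l$ refer to the cycle starting at $\sigma_l$. Let $\vartheta\le M$ be an $(\F_m)$-stopping time, and let $l_0\in\{0,1\}$. Put
\[
I=\{l\ge l_0:\sigma_l<\vartheta\},\qquad\theta=\tau|I|,
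\]
and let $A$ be the total size of the excursions with index in $I$. Then
\begin{gather}
\E A\le\delta\,\E\theta,\qquad\E A^{5/4}\le C\delta\,\E[\theta+\theta^{5/4}],\qquad\E\sum_{l\in I}\Delta_l=0,\label{one1}\\
\E\max_L\Bigl|\sum_{l\in I,\,l\le L}\Delta_l\Bigr|^{5/2}+\E\sum_{l\in I}r_l^{5/2}\le C\,\E[\theta+\theta^{5/4}].\label{one2}
\end{gather}
\end{lemma}

\begin{proof}
The event $\{l\in I\}$ belongs to $\F_{\sigma_l}$, and cycle $l$ is $\F_{\sigma_{l+1}}$-measurable. Given $\F_{\sigma_l}$, this cycle is a translated first cycle with horizon $M-\sigma_l$. By reflection symmetry, $\Delta_l$ is conditionally centred.

Let $Z_l=S_l$ if the cycle is an excursion, and $Z_l=0$ otherwise. Since $S_l\ge1$,
\[
\E[Z_l\mid\F_{\sigma_l}]\le\E[Z_l^{5/4}\mid\F_{\sigma_l}]\le s\tau K_M\le\delta\tau.
\]
Together with Assumption~\ref{ass-Q}(i) and (ii), this gives $\E[r_l^2+r_l^{5/2}\mid\F_{\sigma_l}]\le C\tau$. Sum over $l\in I$, and apply~\eqref{ros1} and~\eqref{ros2} with $\mathcal G_l=\F_{\sigma_{l+1}}$.
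\end{proof}

Let $R(\vartheta)$ be the largest distance from its initial site that the cluster reaches up to time $\vartheta$. Taking $l_0=0$ in~\eqref{one2} gives
\begin{equation}\label{range}
\E R(\vartheta)^{5/2}\le C\,\E[\tau\vartheta+(\tau\vartheta)^{5/4}].
\end{equation}

Now consider the clusters of $j\le k$ individuals, which need not be distinct. A \emph{round} is the interval between two consecutive times that are renewal times for all $j$ clusters. Let $M\ge1$, and let $\vartheta$ be the end of the first round. Let $J\in\R^j$ be the vector of changes of position during that round. Let $\B$ be the event that one of the individuals branches at the first step, and put $T=\tau\vartheta\one_\B$.

On $\B^c$ we have $\vartheta=1$. Conditionally on $\B^c$, distinct individuals take independent steps with law $Q$ and choose independent labels.

\begin{lemma}\label{lem-round}
If $\delta$ is small enough, then
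\[
\E[J\one_\B]=0\qquad\text{and}\qquad\E\bigl[(1+T+T^{5/4}+|J|^{5/2})\one_\B\bigr]\le C\delta\tau.
\]
\end{lemma}

\begin{proof}
First, $\PP(\B)\le ks\tau\le k\delta\tau$.

On $\B$, every step of the round lies in an excursion of one of the clusters. For the first step this is the definition of $\B$. At a time $1\le m<\vartheta$, some cluster is not a singleton. Hence $T\le\sum_iA_i$, where $A_i$ is the variable of Lemma~\ref{lem-one} for cluster $i$ with $l_0=0$. Here $\theta\le\tau\vartheta\le\tau+T$, so~\eqref{one1} gives
\[
\E T\le k\delta(\tau+\E T),\qquad\E T^{5/4}\le C\delta\bigl(\tau+\E T+\E T^{5/4}\bigr).
\]
These moments are finite because $T\le M\tau$. For small $\delta$, both are therefore at most $C\delta\tau$.

The time $\vartheta$ is a renewal time of each cluster. So $J_i$ is the sum of the displacements of the cycles of cluster $i$ that start before $\vartheta$, and $\E J=0$ by~\eqref{one1}. Also $\E[J\one_{\B^c}]=0$, since $Q$ is centred. This proves the first claim.

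The first cycle of each cluster satisfies $\E[|\Delta_0|^{5/2}\one_\B]\le\delta\tau+\Lambda^{5/2}\PP(\B)$. For the remaining cycles, apply~\eqref{one2} with $l_0=1$. In that case $\theta\le T$, so they contribute at most $C\delta\tau$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-exc}}

Let $B\ge1$ be a large constant. For $x\in\R^3$, let $g_1,g_2\ge0$ be the gaps between its ordered coordinates, and set
\[
V(x)=\bigl[(B+g_1)(B+g_2)(2B+g_1+g_2)\bigr]^{5/6}.
\]
Put $\rho=B+\min(g_1,g_2)$, $D=B+\max(g_1,g_2)$ and $w=V/\rho^2$. Since $\rho D^2\le V^{6/5}\le2\rho D^2$, we have
\begin{equation}\label{w}
w\ge\rho^{-7/6}D^{5/3}\ge D^{1/2}\ge\max\bigl(1,\tfrac12V^{1/5}\bigr).
\end{equation}

\begin{lemma}\label{lem-V}
One can fix $B$, depending only on $\Lambda$, so that the following holds.
\begin{enumerate}
\item[(i)] Let three individuals at the sites $x=(x_1,x_2,x_3)$ take independent steps $\xi_1,\xi_2,\xi_3$ with law $Q$ and choose independent uniform labels. Let $\M$ be the event that two of them arrive at the same individual. Then
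\[
\E[V(x+\xi)\one_{\M^c}]\le V(x)-c\tau w(x).
\]
\item[(ii)] For every $x\in\R^3$ there is $p(x)\in\R^3$ such that, for all $J\in\R^3$,
\[
V(x+J)\le V(x)+p(x)\cdot J+Cw(x)(1+|J|^{5/2}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $x_1\le x_2\le x_3$. The polynomial
\[
H(y)=(B+y_2-y_1)(B+y_3-y_2)(2B+y_3-y_1)
\]
is the Vandermonde determinant of $(y_1-B,y_2,y_3+B)$, so it is harmonic. Put $U=H^{5/6}$. Then $V(y)=U(y^\uparrow)$, where $y^\uparrow$ is the increasing rearrangement of $y$.

On the cube $|y-x|_\infty\le\rho/4$, each factor of $H$ is within a factor $2$ of its value at $x$. On this cube we therefore have
\[
U\ge V(x)/8,\qquad|\nabla^lU|\le CV(x)\rho^{-l}\quad(l\le3),
\]
with an absolute constant $C$. Moreover $|\partial_1\log H(x)|\ge1/(B+g_1)$ and $|\partial_3\log H(x)|\ge1/(B+g_2)$. Hence
\[
\sum_i\partial_i^2U(x)=-\tfrac5{36}\,U(x)\,|\nabla\log H(x)|^2\le-\tfrac5{36}\,w(x).
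\]

(i) Take $B\ge4\Lambda$. Taylor's formula and Assumption~\ref{ass-Q}(i) and (ii) give
\[
\E U(x+\xi)\le V(x)-\frac{5\tau}{72\Lambda}\,w(x)+\frac{C\Lambda^2\tau}B\,w(x),
\]
again with an absolute $C$. For large $B$, this is at most $V(x)-c\tau w(x)$.

Let $y=x+\xi$. Rearrangement is a contraction for $|\cdot|_\infty$, so $y^\uparrow$ also lies in the cube. Comparing $y$ and $y^\uparrow$ with the ordered vector $(\max_{i\le l}y_i)_l$ shows that $|y^\uparrow-y|_\infty\le2\sum_{i<l}(y_l-y_i)^-$. By Assumption~\ref{ass-Q}(iii), each term of this sum has mean at most $\Lambda\PP(\M)$. Thus
\[
\E[V(y)-U(y)]\le\frac{C\Lambda}B\,V(x)\,\PP(\M),\qquad\E[V(y)\one_\M]\ge\tfrac18V(x)\,\PP(\M).
\]
For large $B$ the second quantity dominates the first, and (i) follows. We now fix such a $B$, with $B\ge9\Lambda^2$.

(ii) Take $p(x)=\nabla U(x)$. If $|J|_\infty\le\min(g_1,g_2)/4$, then $x+J$ is ordered and lies in the cube. The Taylor remainder is then at most $Cw(x)|J|^2$.

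Otherwise $\rho\le Cz$, where $z=1+|J|$. In this case $|p(x)\cdot J|\le Cw\rho z\le Cwz^2$. Each gap grows by at most $2|J|$, so
\[
V(x+J)\le Cz^{5/6}(D+z)^{5/3}\le Cz^{5/6}D^{5/3}+Cz^{5/2}.
\]
By~\eqref{w}, $D^{5/3}\le w\rho^{7/6}\le Cwz^{7/6}$ and $w\ge1$. Hence $V(x+J)\le Cwz^{5/2}$, which proves (ii).
\end{proof}

We claim that there are constants $\delta\in(0,1]$ and $C_0\ge1$ such that, for every $M\ge0$,
\begin{equation}\label{induction}
sK_M\le\delta\quad\Longrightarrow\quad K_{M+1}\le\max(K_M,C_0).
\end{equation}
Since $K_0=1$, Proposition~\ref{prop-exc} then follows by induction, with $s_1=\delta/C_0$.

Assume~\eqref{hyp}, and consider an excursion with horizon $M+1$. Its first step produces individuals $a_1,\dots,a_j$ within distance $\Lambda$ of the starting site, with $j\le k$ odd. Restart the clock after this step. The cluster is then
\[
Y^{a_1}+\dots+Y^{a_j},
\]
and the horizon is $M$. Let $0=\vartheta_0<\vartheta_1<\cdots$ be the endpoints of the rounds of these $j$ clusters. Let $\V_l$ be the sum of the values of $V$ at the positions at time $\vartheta_l$, over all triples of indices whose three clusters are pairwise different. Note that $\V_0\le C$. Let $N$ be the first $l$ such that $\V_l=0$ or $\vartheta_l=M$.

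\medskip\noindent{\bf The excursion has ended by time $\vartheta_N$.}
This is clear if $\vartheta_N=M$. Otherwise the $j$ clusters are singletons at time $\vartheta_N$, and they take at most two different values. Since $j$ is odd, exactly one value occurs an odd number of times. So their sum is a singleton.

\medskip\noindent{\bf Drift over one round.}
Condition on $\F_{\vartheta_l}$, on the event $\{l<N\}$. Lemma~\ref{lem-round} applies to the next round, because the remaining horizon is at most $M$. Take a triple of different singletons, at the sites $x$. Use Lemma~\ref{lem-V}(i) on $\B^c$ and Lemma~\ref{lem-V}(ii) on $\B$. The linear term has mean zero, since $\E[J\one_\B]=0$. The expected contribution of this triple to $\V_{l+1}$ is therefore at most
\[
\PP(\B^c)\bigl(V(x)-c\tau w(x)\bigr)+\PP(\B)V(x)+C\delta\tau w(x).
\]
Fix $\delta$ so small that Lemma~\ref{lem-round} holds, that $\PP(\B)\le1/2$, and that $C\delta\le c/4$. The contribution is then at most $V(x)-c\tau w(x)/4$. No new triple can appear, since equal clusters stay equal. Summing over the triples and using~\eqref{w}, we obtain
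\begin{equation}\label{drift}
\E[\V_{l+1}\mid\F_{\vartheta_l}]\le\V_l-c_1\tau\V_l^{1/5}\qquad\text{on }\{l<N\}.
\end{equation}

\medskip\noindent{\bf The number of rounds.}
For $z\ge0$, the function $v\mapsto(v^{4/5}+z)^{5/4}$ is increasing and concave. Also $(v-c_1\tau v^{1/5})^{4/5}\le v^{4/5}-\frac45c_1\tau$ whenever $v>0$ and the left-hand side is defined. By~\eqref{drift} and Jensen's inequality,
\[
\bigl(\V_l^{4/5}+\tfrac45c_1\tau l\bigr)^{5/4},
\]
stopped at $N$, is a supermartingale. Hence $\E(\tau N)^{5/4}\le C$.

\medskip\noindent{\bf Conclusion.}
Let $T_l$ be the variable $T$ of the round starting at $\vartheta_l$. Then $\tau\vartheta_N\le\tau N+\sum_{l<N}T_l$. Lemma~\ref{lem-round} and~\eqref{ros2} give
\[
\E(\tau\vartheta_N)^{5/4}\le C\,\E[\tau N+(\tau N)^{5/4}]\le C.
\]
The excursion lasts at most $1+\vartheta_N$ steps. Its radius is at most $\Lambda+\max_iR_i(\vartheta_N)$, where $R_i$ refers to $Y^{a_i}$. By~\eqref{range}, its size satisfies $\E S^{5/4}\le C_0$, with $C_0$ depending only on $\Lambda$ and $k$. This proves~\eqref{induction} and the proposition.\qed

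\subsection{Proof of Proposition~\ref{prop-pair}}

By Proposition~\ref{prop-exc}, \eqref{hyp} holds for all $M$ with $\delta=sC_0$, which is as small as we wish. The bound~\eqref{pair3} follows from~\eqref{range} with $\vartheta=M$. For the other two bounds we may assume that $a\ne a'$ and $M\ge1$.

For $\ell\ge1$, define
\[
f(z)=\sqrt z+\ell\log(1+z/\ell),\qquad F(g)=f(B+|g|).
\]
For $z\ge1$ we have $f(z)\le2z$, $0<f'(z)\le3/2$, and $-f''(z)=\frac14z^{-3/2}+\ell(\ell+z)^{-2}$.

Consider one round of the two clusters, starting from different singletons with gap $g\ge0$. Given $\B^c$, the gap changes by $\zeta=\xi-\xi'$. Since $B\ge4\Lambda$, Taylor's formula gives
\[
\E f(B+g+\zeta)\le F(g)-c\tau|f''(B+g)|.
\]
Next, $F(g+\zeta)-f(B+g+\zeta)\le3(g+\zeta)^-$. The mean of this term is at most $3\Lambda\PP(\M)$, where $\M$ is the event that the two individuals merge. On $\M$ we have $F(g+\zeta)=f(B)\ge\sqrt B\ge3\Lambda$. Therefore
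\[
\E[F(g+\zeta)\one_{\M^c}]\le F(g)-c\tau|f''(B+g)|.
\]
On $\B$, let $\zeta$ again denote the change of the signed gap. By concavity of $f$,
\[
F(g+\zeta)\le F(g)+f'(B+g)\bigl(\zeta+2(g+\zeta)^-\bigr).
\]
Moreover $(g+\zeta)^-\le(1+|\zeta|)^{5/2}(1+g)^{-3/2}$. Lemma~\ref{lem-round} now gives
\[
\E[(F(g+\zeta)-F(g))\one_\B]\le C\delta\tau(1+g)^{-3/2}\le C\delta\tau|f''(B+g)|.
\]
Let $G_l$ be the distance between the two positions at time $\vartheta_l$. Put $F_l=F(G_l)$ if the clusters differ at that time, and $F_l=0$ otherwise. For $s_0$ small enough, independently of $\ell$, we have shown that
\begin{equation}\label{drift2}
\E[F_{l+1}\mid\F_{\vartheta_l}]\le F_l-c\tau\ell(\ell+B+G_l)^{-2}
\end{equation}
as long as the clusters differ and $\vartheta_l<M$.

To prove~\eqref{pair1} we may assume that $t\ge1$. Take $\ell=\sqrt t$. Let $N$ be the first $l$ such that $F_l=0$, or $G_l\ge\ell$, or $\vartheta_l=M$. By~\eqref{drift2},
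\[
\E F_N+\frac c\ell\,\E[\tau N]\le F(g)\le C(1+g).
\]
Lemma~\ref{lem-round} gives $\E[\tau\vartheta_N]\le C\,\E[\tau N]\le C\ell(1+g)$. If $Y_M^a\ne Y_M^{a'}$, then either $F_N\ge\ell\log2$ or $\tau\vartheta_N=\ell^2$. By Markov's inequality, each of these events has probability at most $C(1+g)/\ell$.

To prove~\eqref{pair2}, run the supermartingale $F_l$ until $\vartheta_l=M$, and let $\ell\to\infty$. The final distance $G$ between the positions then satisfies $\E[G;\,Y_M^a\ne Y_M^{a'}]\le C(1+g)$. It remains to average over the two coins. If the two extreme sites of $Y_M^a\cup Y_M^{a'}$ belong to different clusters, then $G$ equals the diameter with probability at least $1/4$. If they belong to the same cluster, the mean of $G$ is at least half the diameter. This proves~\eqref{pair2}.\qed

\subsection{Proof of Theorem~\ref{thm-main}}

Apply Lemma~\ref{lem-dual} and Proposition~\ref{prop-pair} with $M=m-1$. Put $Z=Y_M^a+Y_M^{a'}$, a set of even cardinality.

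(i) The product in Lemma~\ref{lem-dual} equals $1$ when $Z=\emptyset$. So $\E[1-u_m(x)u_m(y)]\le2\PP(Z\ne\emptyset)$, and~\eqref{pair1} applies.

(ii) If $u_0=0$, then $\Gamma(y-x):=\E[1-u_m(x)u_m(y)]=\PP(Z\ne\emptyset)$. By~\eqref{pair3}, there is $C_1$ such that the two clusters are disjoint with probability at least $1/2$ when $|x-y|\ge C_1\sqrt{t_m}$. Clusters are nonempty, so $\Gamma\ge1/2$ at these distances.

For $v_1,v_2,v_3\in[-1,1]$ we have $1-v_1v_3\le(1-v_1v_2)+(1-v_2v_3)$. Hence $\Gamma(lz)\le l\,\Gamma(z)$ for every integer $l\ge1$. For $z\ne0$, take $l=\lceil C_1\sqrt{t_m}/|z|\rceil$.

(iii) The product in Lemma~\ref{lem-dual} also equals $1$ when $Z$ lies entirely on one side of $[-L,L]$. Let $Z$ correspond to $x=y=0$. By translation invariance,
\[
h\sum_z\E[1-u_m(z)^2]\le2\,\E[\diam Z+2L+h;\,Z\ne\emptyset].
\]
By~\eqref{pair2}, this is at most $C(1+L)$.\qed

\subsection{Proof of Proposition~\ref{prop-conv} and Corollary~\ref{cor-spde}}\label{sec-conv}

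The right-hand side of~\eqref{scheme} is an average of spins, so the domain is preserved. Put $\zeta_m(x)=n^{-1}\sum_i\eta_m(x,i)-\varphi(u_m(x))$, and view $Q$ as a convolution operator. Then
\[
u_m=Q^mu_0+\tau\sum_{l<m}Q^{m-l}b(u_l)+\sum_{l<m}Q^{m-l}\zeta_l.
\]
The first term converges locally uniformly to the heat flow of $u_0$.

For two grid points, let $d=|x-x'|+|t_m-t_{m'}|^{1/2}$. The binomial kernel satisfies
\[
\sum_y|Q^m(x-y)-Q^{m'}(x'-y)|\le Cd\,t_{m\wedge m'}^{-1/2}.
\]
Since $b$ is bounded, the second term is equicontinuous on bounded time intervals.

The Fourier transform of $Q$ is $\cos^2(h\lambda/2)$, and $1-\cos^2(h\lambda/2)$ is comparable to $\tau\lambda^2$ for $|\lambda|\le\pi/h$. Parseval's identity therefore gives
\[
\frac\tau h\sum_{l\ge0}\sum_y\bigl|\one_{l<m}Q^{m-l}(x-y)-\one_{l<m'}Q^{m'-l}(x'-y)\bigr|^2\le C\int_\R\min(d^2,\lambda^{-2})\dd\lambda\le Cd.
\]
Each $\zeta_l(y)$ is a sum of $n$ martingale differences bounded by $2/n$, and $1/n=\tau/h$. By Burkholder's inequality, the increments of the third term have $q$-th moments at most $C_qd^{q/2}$, for every $q\ge2$. Kolmogorov's criterion now gives tightness.

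Let $\psi\in C_c^\infty(\R)$ and $\langle v,\psi\rangle_h=h\sum_xv(x)\psi(x)$. Then
\[
\langle u_{m+1}-u_m,\psi\rangle_h=\tau\bigl(\tfrac12\langle u_m,\psi''\rangle_h+\langle b(u_m),\psi\rangle_h\bigr)+O(\tau^2)+\langle\zeta_m,Q\psi\rangle_h.
\]
The last term is a martingale difference. Its conditional variance is $\tau\langle1-u_m^2,\psi^2\rangle_h+O(\tau^2)$, and its fourth moment is $O(\tau^2)$. So every limit point satisfies Definition~\ref{def-sol}. Uniqueness in law proves Proposition~\ref{prop-conv}.

The bounds of Theorem~\ref{thm-main} pass to the limit, by bounded convergence for (i) and (ii) and by Fatou's lemma for (iii). They are uniform in $u_0$. Under an invariant law, letting $t\to\infty$ thus gives $u(x)u(y)=1$ almost surely for all $x,y$. This proves Corollary~\ref{cor-spde}.\qed

\section{Generalisations}\label{sec-gen}

We now apply Propositions~\ref{prop-exc} and~\ref{prop-pair} with $h=1$ and $\tau\to0$. Constants may depend on the migration rates and on $\nu$.

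\subsection{The stepping stone model}

For $\kappa>0$ and independent Brownian motions $(\beta_x)_{x\in\Z}$, the nearest neighbour version of the symmetric model of~\cite{BEM} is
\begin{equation}\label{bem}
\dd p_x=\Bigl(\frac\kappa2(p_{x+1}+p_{x-1}-2p_x)+2s\,p_x(1-p_x)(1-2p_x)\Bigr)\dd t+\sqrt{p_x(1-p_x)}\dd\beta_x.
\end{equation}

\begin{corollary}
There is $s_0(\kappa)>0$ such that, for $s\le s_0(\kappa)$, $t\ge1$ and every initial state in $[0,1]^\Z$,
\[
\E\bigl[p_x(t)(1-p_y(t))\bigr]\le C(1+|x-y|)\,t^{-1/2}.
\]
In particular, the two types do not coexist in any invariant law.
\end{corollary}

\begin{proof}
The process $u=1-2p$ has reaction term $s(u^3-u)$ and noise coefficient $\sqrt{1-u^2}$. Use the scheme~\eqref{scheme} with $h=1$, $\tau=1/n$, $Q(\pm1)=\kappa\tau/2$ and $Q(0)=1-\kappa\tau$.

Assumption~\ref{ass-Q} holds uniformly for large $n$. Indeed, both sides of (iii) are of order $\tau$ for $g=0$ and of order $\tau^2$ for $g=1$. The left-hand side vanishes for $g\ge2$.

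The increments of each coordinate have the required conditional mean and variance up to $O(\tau^2)$. Their fourth moments, and the covariances between different sites, are $O(\tau^2)$. So the scheme is tight and its limit points solve~\eqref{bem}, whose solution is unique~\cite{ShSh}. Conclude with Lemma~\ref{lem-dual}, the bound~\eqref{pair1}, and the inequality $2p_x(1-p_y)\le1-u_xu_y$.
\end{proof}

\subsection{Branching annihilating random walks}

Let $\mu$ be a symmetric family of jump rates on $\Z$ that is positive exactly on $\{1\le|y|\le R\}$, for some $R\ge1$. Let $\nu$ be a finitely supported, reflection invariant law on lists of integers of odd length at least $3$. Each particle jumps by $y$ at rate $\mu(y)$. At rate $s$, a particle at $x$ is replaced by particles at $x+y_1,\dots,x+y_j$, where the list has law $\nu$. Two particles at the same site annihilate at once.

Let $Y_t^A$ be this process started from $A\subset\Z$. In the graphical construction~\cite{Gr}, $Y_t^A=\sum_{x\in A}Y_t^x$ modulo $2$.

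\begin{theorem}\label{thm-barw}
There is $s_0(\mu,\nu)>0$ such that the following holds for $s\le s_0$ and $t\ge1$.
\begin{enumerate}
\item[(i)] If $A$ is finite and even, then $\PP(Y_t^A\ne\emptyset)\le C\diam(A)\,t^{-1/2}$. For $A=\{0,1\}$, this probability is at least $ct^{-1/2}$.
\item[(ii)] Started from one particle and viewed modulo translations, the process is positive recurrent.
\item[(iii)] For every $A\subset\Z$, $\ \PP(0\in Y_t^A)\le Ct^{-1/2}$. If $A$ is a Bernoulli set of density $1/2$, this probability is at least $ct^{-1/2}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $n=h=1$ and $Q(y)=\tau\mu(y)$ for $y\ne0$. Assumption~\ref{ass-Q} holds uniformly for small $\tau$. Indeed, for $g\le R$ the expectation in (iii) is $O(\tau)$ and the probability is at least $c\tau$. For $R<g<2R$ the same is true with $\tau^2$ in place of $\tau$. For $g\ge2R$ the expectation vanishes.

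As $\tau\to0$, any finite family of discrete clusters converges in law to its continuous-time version, which is a nonexplosive chain on a countable space. By Fatou's lemma, \eqref{pair1}--\eqref{pair3} hold in continuous time.

(i) For the upper bound, pair consecutive points of $A$ and use~\eqref{pair1}. For the lower bound, \eqref{pair3} gives $\PP(Y_t^0\ne Y_t^l)\ge1/2$ for $l=\lceil C\sqrt t\,\rceil$. This probability is at most $l\,\PP(Y_t^0\ne Y_t^1)$.

(ii) Let $M\to\infty$ and then $\tau\to0$ in Proposition~\ref{prop-exc}. The time from a branching of a singleton to the next singleton state then has a finite moment of order $5/4$.

(iii) We first bound the number of particles in the discrete model. Let $P$ be the largest cardinality of the cluster during an excursion. Define $K'_M$ as $K_M$ was defined, with $P^{10}$ in place of $S^{5/4}$.

In the proof of Proposition~\ref{prop-exc} we have $P\le\sum_iP_i$, where $P_i$ is the largest cardinality of $Y^{a_i}$ up to time $\vartheta_N$. Bound $P_i^{10}$ by $1$ plus the sum of the values of $P^{10}$ over the excursions of $Y^{a_i}$ that start before $\vartheta_N$. Since $\E[\tau\vartheta_N]\le C$, this gives
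\[
K'_{M+1}\le k^{10}(1+CsK'_M).
\]
After decreasing $s_0$, induction gives $K'_M\le2k^{10}$ for all $M$. By H\"older's inequality and Proposition~\ref{prop-exc}, an excursion therefore satisfies $\E[P;\,S\ge z]\le Cz^{-9/8}$.

Now let $t=M\tau$, and decompose according to the last time $m\le M$ at which $Y^1$ is a singleton. If $m<M$, an excursion of size at least $1+t-t_m$ starts at time $m$. Clusters that differ at time $M$ also differ at time $m$. By the Markov property and~\eqref{pair1},
\[
\E\bigl[|Y_M^1|;\,Y_M^1\ne Y_M^0\bigr]\le Ct^{-1/2}+C\tau\sum_{m<M}(1+t_m)^{-1/2}(1+t-t_m)^{-9/8}\le Ct^{-1/2}.
\]
By Fatou's lemma, this bound also holds in continuous time.

The number of sites $x$ with $0\in Y_t^x$ has mean $\E|Y_t^0|<\infty$. If $0\in Y_t^A$, there is thus a smallest such $x$ in $\Z$, and it satisfies $Y_t^x\ne Y_t^{x-1}$. By translation invariance,
\[
\PP(0\in Y_t^A)\le\sum_x\PP(0\in Y_t^x,\ Y_t^x\ne Y_t^{x-1})=\E\bigl[|Y_t^1|;\,Y_t^1\ne Y_t^0\bigr]\le Ct^{-1/2}.
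\]
For the Bernoulli set, $\PP(0\in Y_t^A)=\frac12\PP(0\in\bigcup_xY_t^x)$. The law of this union is translation invariant. By~\eqref{pair3}, it meets $[-C\sqrt t,C\sqrt t\,]$ with probability at least $1/2$. The lower bound follows.
\end{proof}

\subsection{The Neuhauser--Pacala and rebellious voter models}

Both are spin systems $\eta_t\in\{-1,1\}^\Z$ with a parameter $\alpha\in[0,1]$. In the symmetric Neuhauser--Pacala model of range $R$~\cite{NP}, the spin at $x$ flips at rate
\[
\alpha f+(1-\alpha)f(1-f),
\]
where $f$ is the fraction of the $2R$ neighbours of $x$ that disagree with it. In the rebellious voter model~\cite{SS1}, it flips at rate
\[
\sum_\pm\Bigl(\alpha\one_{\{\eta(x)\ne\eta(x\pm1)\}}+(1-\alpha)\one_{\{\eta(x\pm1)\ne\eta(x\pm2)\}}\Bigr).
\]

\begin{corollary}
For each of these models there is $\alpha_0<1$ such that, for $\alpha\in[\alpha_0,1]$, $t\ge1$ and every initial state,
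\[
\PP(\eta_t(x)\ne\eta_t(y))\le C|x-y|\,t^{-1/2}.
\]
In particular there is no coexistence. From a step initial state, the expected number of disagreeing nearest neighbour pairs is bounded in time. For the rebellious voter model, the interface process modulo translations is positive recurrent.
\end{corollary}

\begin{proof}
Divide all rates by $\alpha$. In both models, the spin at $x$ then copies $\eta(x+y)$ at rate $\mu(y)$. At rate $s$ it takes the value $\prod_l\eta(x+y_l)$, where the list has law $\nu$.
\begin{itemize}
\item For the Neuhauser--Pacala model, $\mu$ is the uniform law on the neighbours of $0$. The list is $(0,y,y')$ with $y,y'$ independent of law $\mu$, and $s=(1-\alpha)/(2\alpha)$.
\item For the rebellious voter model, $\mu(\pm1)=1$. The list is $\pm(0,1,2)$ with a fair sign, and $s=2(1-\alpha)/\alpha$.
\end{itemize}
Tracing the graphical construction backwards, as in Lemma~\ref{lem-dual}, gives
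\[
\E[\eta_t(x)\eta_t(y)]=\E\prod_{z\in Y_t^x+Y_t^y}\eta_0(z).
\]
The first claim now follows from Theorem~\ref{thm-barw}(i). The second follows from~\eqref{pair2}, as in the proof of Theorem~\ref{thm-main}(iii).

In the rebellious voter model, a disagreeing edge jumps to each neighbouring edge at rate $\alpha$. For each side, at rate $1-\alpha$, it switches the two nearest edges on that side. After the time change, the interface process is thus the walk of Theorem~\ref{thm-barw} with the same $\mu$, $\nu$ and $s$. Part (ii) of that theorem gives the last claim.
\end{proof}

Coexistence holds for large $s$ in~\eqref{bem}~\cite{BEM}. It also holds for small $\alpha$ in the rebellious voter model~\cite{SS1} and in the Neuhauser--Pacala model with $R\ge2$~\cite{NP}. Each of these models therefore has both a coexistence phase and a nontrivial inactive phase.

\end{document}
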